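\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}\newcommand{\FV}{\mathrm{FV}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}\newcommand{\fz}{\mathfrak z}

\title{Higher filling functions of Lie groups from coset complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every $n$ we determine which connected Lie groups and polycyclic groups have polynomially bounded integral filling functions in all dimensions up to $n$. The answer is a convexity condition on the weights of the homology of the exponential radical. In the first dimension where it fails, the filling function is at least $\exp(v^\epsilon)$. This extends to all dimensions the criterion of Cornulier and Tessera for the Dehn function.
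\end{abstract}
\maketitle

\section{Introduction}
For a contractible Riemannian manifold and $n\ge2$, the filling function $\FV^n(v)$ is the mass needed to fill every integral Lipschitz $(n-1)$--cycle of mass at most $v$. The problem of estimating these functions for solvable groups goes back to Gromov \cite[\S5]{Gr}. Every connected Lie group, and hence every polycyclic group, is quasi-isometric to a \emph{triangulable} group, that is, a closed connected group of real triangular matrices \cite[\S1.3]{CT}. So it suffices to treat such a group $G$ with a left-invariant metric.

Cornulier and Tessera \cite{CT}, building on the $p$--adic work of Abels \cite{Ab}, characterized the groups $G$ whose Dehn function is polynomially bounded. In higher dimensions there are results for special families, notably the groups $\mathrm{Sol}_{2n+1}$ \cite{Yo}, horospheres in symmetric spaces \cite{LY1}, and, on the semisimple side, arithmetic groups \cite{LY2,SW}. To our knowledge no general criterion has been published for any $n\geq3$.

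Put $V=\fg/[\fg,\fg]$. A Cartan subalgebra $\fg_0$ decomposes $\fg$ into generalized eigenspaces $\fg_\alpha$ with $\alpha\in V^*$. Those with $\alpha\ne0$ generate a nilpotent ideal $\fu$, the Lie algebra of the \emph{exponential radical} $U$. The Lie algebra homology $H_i(\fu)$ is graded by $V^*$, and the weights of $H_1(\fu)$ are called \emph{principal}. Consider the following condition.
\begin{itemize}
\item[$(T_n)$] If $i\ge1$, $k\ge0$ and $i+k\le n$, then $0$ is not in the convex hull of one weight of $H_i(\fu)$ and $k$ principal weights.
\end{itemize}
Condition $(T_1)$ always holds. Condition $(T_2)$ says that the two obstructions of \cite{CT} are absent.

\begin{thm}\label{main}
Let $G$ be a triangulable group and $n\ge2$. The functions $\FV^2,\dots,\FV^n$ are all polynomially bounded if and only if $(T_n)$ holds. If $(T_{n-1})$ holds and $(T_n)$ fails, then there are $\epsilon,C>0$ such that
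$$\exp(v^\epsilon)\le \FV^n(v)\le\exp(Cv)\quad\text{for all large }v.$$
\end{thm}

Filling functions are quasi-isometry invariants, so we obtain a gap theorem.

\begin{cor}
If a connected Lie group or a polycyclic group has a filling function which is not polynomially bounded, then the first such function is at least $\exp(v^\epsilon)$ for some $\epsilon>0$ and all large $v$.
\end{cor}

From $n=3$ on there is an obstruction which mixes higher homology with principal weights, see \S\ref{mixed}. We do not determine the degrees of the polynomials, nor the behaviour above the first exceptional dimension.

The starting point is a method of Okay \cite[\S3]{Ok}. He shows that a poset of cosets in a finite nilpotent group is spherical by cutting it along a normal subgroup with cyclic quotient and controlling the gluing maps by explicit homotopies. We model $G$ by a complex of cosets in an ultrapower of $U$ and iterate this decomposition along a central series. This shows that the homology in degree $s$ is carried by subgroups whose weights span at most $s$ dimensions. Explicit homotopies then make the action of $U$ so nearly nilpotent that the homology is detected by coinvariants, which we can compute.

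Several other ideas are borrowed. Coset complexes of contracted subgroups come from \cite{Ab,AH}, and convexity conditions on $n$ principal weights occur in \cite{Aa}. Polynomial filling is treated by homological algebra in \cite{Me,SW}. Lemma \ref{transfer} is a homological form of Gromov's trick, as used in \cite{CT}. The induction in \S\ref{nil} follows the pattern of Nomizu's theorem \cite{No} and of the localization of nilpotent groups \cite{HMR}.

In \S\ref{prelim} we translate filling into the vanishing of homology and introduce the coset complex, which is decomposed in \S\ref{decomp}. In \S\ref{nil} we compare two weighted homologies of a nilpotent Lie group. Theorem \ref{main} is proved in \S\ref{proof}, and \S\ref{ex} contains examples.

\section{Preliminaries}\label{prelim}
We first set up a category in which exactness means polynomial filling. The letter $C$ denotes constants which may change from line to line.

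\subsection{Polynomial homological algebra}
A \emph{weighted set} is a set $Y$, of cardinality at most the continuum, with a function $w\colon Y\to[2,\infty)$. Products carry the product weight. A map $f$ is \emph{polynomial} if $w(f(y))\le w(y)^C$. Two weights are \emph{equivalent} if the identity is polynomial in both directions. An abelian group with a subadditive symmetric norm is weighted by $2+\|x\|$. We norm $\Z[Y]$ by $\|\sum n_yy\|=\sum|n_y|w(y)$.

The groups $\Z[Y]$ and their polynomial homomorphisms form an additive category. It has weak kernels: take the free group on the weighted set $\ker f$. Hence the finitely presented contravariant additive functors on it form an abelian category $\bP$, in which the $\Z[Y]$ supply enough projectives \cite{Fr}. We write $M(I)$ for the value of $M$ at $\Z[I]$. A sequence is exact if and only if it is exact at every $I$.

A normed abelian group $A$ defines the object for which $A(I)$ is the group of polynomial maps $I\to A$. Thus a complex of normed groups has $H_j=0$ in $\bP$ exactly when every $j$--cycle $z$ bounds a chain of norm at most $(2+\|z\|)^C$. The identity map from a larger norm to a smaller one is a monomorphism, and usually has a nonzero cokernel. Homology of weighted objects is always taken in $\bP$.

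The rule $\Z[Y]\otimes\Z[Y']=\Z[Y\times Y']$ extends to a right exact tensor product. Each $\Z[Y]$ is flat, because a cycle $\sum z_y\otimes y$ can be filled by filling each $z_y$.

A \emph{weighted group} $\Gamma$ has polynomial multiplication and inversion. For an object $M$ with an action of the ring $\Z[\Gamma]$, the bar complex defines $H_*(\Gamma;M)$, and $H_0$ is the object $M_\Gamma$ of coinvariants. In all our extensions $K\to\Gamma\to\bar\Gamma$, a section identifies $\Gamma$ with $K\times\bar\Gamma$ up to equivalence of weights. Then $\Z[\Gamma]$ is free over $\Z[K]$, and the usual double complex gives the Hochschild--Serre spectral sequence in $\bP$.

Let $\R^\lin$ and $\R^{\log}$ denote $\R$ with the norms $|x|$ and $\log(1+|x|)$. They contain the unit object $\Z$ and the ring $\Z^{\log}$ respectively. Put
$$\T=\R^{\log}/\R^\lin=\Z^{\log}/\Z .$$
This is an $\R^\lin$--module. As index sets, $\N$ and $\Z$ have the weight $2+|m|$, and we write their elements as powers $t^m$. For an integer $b\ge2$ there is an exact sequence
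\begin{equation}\label{digits}
0\to\Z[\N]\xrightarrow{\,t-b\,}\Z[\N]\xrightarrow{\,t\mapsto b\,}\Z^{\log}\to0 .
\end{equation}
Surjectivity is expansion in base $b$. If $f(b)=0$, the coefficients of $f/(t-b)$ are bounded by the $\ell^1$--norm of $f$, which gives exactness in the middle. For $b=1$ the same holds with $\Z$ in place of $\Z^{\log}$.

\subsection{Scales}
A homomorphism $\Z[Y]\to\Z[Y']$ is \emph{short} if it is polynomial and sends each basis element to a sum of boundedly many signed basis elements. A \emph{scale} $\omega$ consists of a nonprincipal ultrafilter on $\N$ and numbers $w_r\ge2$. Let $Y^\omega$ be the set of sequences $(y_r)$ with $w(y_r)\le w_r^C$ for some $C$, modulo the ultrafilter. A complex $A$ with short differentials gives an ordinary complex $A^\omega$ of free abelian groups $\Z[Y^\omega]$.

\begin{lem}\label{transfer}
Let $A$ be a non-negatively graded complex with short differentials, and let $\phi\colon\Z[\Lambda]\otimes A\to A$ be a short chain map. Suppose that $\phi_\lambda$ kills $H_j(A^\omega)$ for all scales $\omega$, all $\lambda\in\Lambda^\omega$ and all $j\le s$. Then the iterate $\Z[\Lambda^{s+1}]\otimes A\to A$ is zero on $H_j$ in $\bP$ for $j\le s$. In particular, a short chain map which is a quasi-isomorphism at every scale is a quasi-isomorphism in $\bP$.
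\end{lem}
\begin{proof}
For each $c$ there is $c'$ with the following property: if $z$ is a cycle of degree at most $s$ with at most $c$ terms, then $\phi_\lambda z$ bounds a chain with at most $c'$ terms and of norm at most $(w(\lambda)+\|z\|)^{c'}$. Otherwise, counterexamples $(\lambda_r,z_r)$ for $c'=r$ contradict the hypothesis at the scale $w_r=w(\lambda_r)+\|z_r\|$.

Suppose that $h$ is a null-homotopy of $\phi'=\phi_{\lambda_{j-1}}\cdots\phi_{\lambda_0}$ in degrees below $j$, short in all variables. For a basis element $y$ of degree $j$, the cycle $\phi'y-h\partial y$ has boundedly many terms. Filling its image under $\phi_{\lambda_j}$ extends $\phi_{\lambda_j}h$ to a short null-homotopy of $\phi_{\lambda_j}\phi'$ in degree $j$. For the last statement use the identity of the mapping cone.
\end{proof}

\subsection{Triangulable groups}
Put $N=G/U$, a nilpotent group, and let $a\colon G\to V$ be the natural map. We abbreviate $\alpha(a(g))$ to $\alpha(g)$. For $a\in V$ let $\delta_a$ be the automorphism of $\fu$ equal to $e^{\alpha(a)}$ on $\fu_\alpha$. Choose Euclidean norms making the weight spaces orthogonal, and write $\|u\|$ for $\|\log u\|$ in a nilpotent group.

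A linear section $\fg/\fu\to\fg_0$ gives a section $x\mapsto\tilde x$ of $G\to N$, and coordinates $g=u\tilde x$. The cocycle of this section is polynomial. The map $\mathrm{Ad}\,\tilde x$ on $\fu$ is $\delta_{a(x)}$ times a graded unipotent automorphism which is polynomial in $x$. Hence
$$w_{\log}(g)=2+\log(1+\|u\|)+\|x\|,\qquad w_\lin(g)=1+\|u\|+\|x\|+e^{\|a(g)\|}$$
define weighted groups $G^{\log}$ and $G^\lin$. The weight $w_{\log}$ is equivalent to $2+d(1,g)$, because $U$ is exponentially distorted \cite{Os}. Also $w_\lin(g)\le Ce^{Cd(1,g)}$.

Let $X=X(G)$ be the simplicial set of all tuples $(g_0,\dots,g_q)$ in $G$, with the weight $w_{\log}(g_0)+\max_jw_\lin(g_0^{-1}g_j)$. Its chain complex is the bar complex for $H_*(G^\lin;\Z[G^{\log}])$, and $G^{\log}$ acts on it from the left.

We use the standard coarse description of filling, a consequence of the deformation theorem \cite[Ch.~10]{Ep}. Up to linear changes of argument and value and linear error terms, $\FV^n$ counts the tuples of diameter at most $R$ needed to fill a cycle made of $v$ tuples of diameter at most $1$. Here $R$ is any sufficiently large constant.

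\begin{pro}\label{link}
Let $n\ge2$. Every $(n-1)$--cycle $z$ of $X$ bounds a chain of norm at most $(\|z\|+\FV^n(\|z\|^C))^C$. The function $\FV^n$ is polynomially bounded if and only if $\tilde H_{n-1}(X)=0$. It is always at most exponential.
\end{pro}
\begin{proof}
Let $c_\lambda\colon G\to G$ multiply $\log u$ and $\log x$ by $\lambda\in[0,1]$. Define a singular simplex $\Sigma(g_0,\dots,g_q)$ by coning $\Sigma(g_1,\dots,g_q)$ to $g_0$ along the paths $g_0c_\lambda(g_0^{-1}\,\cdot\,)$. This is equivariant and compatible with faces. In our coordinates the group operations and their derivatives are bounded by powers of $w_\lin$. So if $\sigma$ has weight $W$, then $\Sigma(\sigma)$ is $W^C$--Lipschitz, and tuples in its image have weight at most $W^C$. If $\sigma$ has bounded diameter, so does $\Sigma(\sigma)$.

Given a chain of norm $W$, apply $\Sigma$, subdivide barycentrically $O(\log W)$ times, and take the tuples of vertices. This gives a chain of tuples of diameter at most $1$. It has norm at most $W^C$, and so does the subdivision homotopy.

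For the first claim, subdivide $z$, fill the result, and discard the components of the filling which do not meet it. The remaining tuples are close enough to the identity to give the bound.

Conversely, split a cycle of $v$ small tuples into connected components and translate each to the identity. Each then has norm at most $(2+v)^C$. If $\tilde H_{n-1}(X)=0$, it bounds a chain of polynomial norm. Subdividing this chain and adding the subdivision homotopy of its boundary gives a filling by polynomially many tuples of bounded diameter. Without any hypothesis we can use the cone to the identity, which has norm at most $e^{Cv}$.
\end{proof}

\subsection{Coset complexes}
For a tuple $\sigma=(u_0,\dots,u_q)$ in $U$, consider the convex function
$$F_\sigma(a)=\max_{i,j}\|\delta_{-a}\log(u_i^{-1}u_j)\|,\qquad a\in V.$$
The \emph{coset complex} $\cC$ consists of all these tuples, with the weight
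$$\max_j\log(1+\|u_j\|)+\inf_{a\in V}\big(2+\|a\|+F_\sigma(a)\big).$$
For $\beta\in V^*$ let $\cC_\beta$ be $\cC\times\Z$ with a larger weight: for $(\sigma,m)$ add $|m|$ to the expression above, and add $2^me^{-\beta(a)}$ inside the infimum. Put
$$B_\beta=C_*(\cC\times\Z)/C_*(\cC_\beta).$$
Let $\T_\beta$ be $\T$ with $g\in G^\lin$ acting by $e^{\beta(g)}$. Let $A_\beta=A_\beta(G)$ be the bar complex of $G^\lin$ with coefficients in $\Z[G^{\log}]\otimes\T_\beta$.

\begin{pro}\label{compare}
There are a $U^{\log}$--equivariant isomorphism $H_*(X)\cong H_*(\cC)$ and an equivariant long exact sequence
$$H_s(B_\beta)\xrightarrow{\,t-2\,}H_s(B_\beta)\to H_s(A_\beta)\to H_{s-1}(B_\beta).$$
\end{pro}
\begin{proof}
Up to equivalence of weights, $X$ is the diagonal of the bisimplicial set of pairs $(\sigma,\tau)$ of tuples in $U$ and $N$, weighted by
$$1+\max_j\log(1+\|u_j\|)+e^{\operatorname{diam}a(\tau)}+\max_{x\in\tau}\big(\|x\|+F_\sigma(a(x))\big).$$
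The Eilenberg--Zilber maps are short, so we may use the double complex. Its augmentation $(\sigma,\tau)\mapsto\sigma$ onto $C_*(\cC)$ is an epimorphism by the definition of the weight.

For fixed $\sigma$, take a reduced cycle in the variable $\tau$ of norm $W$, and one of its vertices $x_0$. Contract it along the paths $x_0\exp(\lambda\log(x_0^{-1}x))$ in $\lceil W^C\rceil$ equal steps. In $V$ these paths are segments, and the steps have length at most $1$. By convexity of $F_\sigma$, the resulting prisms have total norm at most $W^C$. So the augmented rows are exact in $\bP$, and $H_*(X)\cong H_*(\cC)$.

Let $X_\beta$ be $X\times\Z$ with the weight increased by $2^me^{-\beta(g_0)}$. This term is also convex, so the same argument gives $B_\beta\simeq B'=C_*(X\times\Z)/C_*(X_\beta)$. Multiplying coefficients by $e^{\beta(g_0)}$ identifies $A_\beta$ with $C_*(X)\otimes\R^{\log}$ modulo the chains whose coefficients $y$ are measured by $|y|e^{-\beta(g_0)}$. So $t\mapsto2$ defines a chain map $B'\to A_\beta$.

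We claim that $0\to B'\xrightarrow{t-2}B'\to A_\beta\to0$ is exact. Shift $m$ by the integer part of $\beta(g_0)/\log2$ on each simplex. In degree $q$ the sequence becomes $C_q(X)$ tensored with the quotient of \eqref{digits}, for $b=2$, by the analogous resolution of $\Z$ in which $t^m$ has weight $2^{m+1}$. This quotient is exact, which proves the claim.
\end{proof}

\begin{lem}\label{contract}
Suppose that all weights of $\fu$ are positive on some $v\in V$. Then $\tilde H_*(X)=0$. If also $\beta(v)>0$, then $H_*(A_\beta)=0$.
\end{lem}
\begin{proof}
Taking $a$ to be a multiple of $v$ bounds the infimum in the weight of $\cC$, or of $\cC_\beta$, linearly in the other terms. So the cone to the identity contracts $\cC$, and $B_\beta=0$.
\end{proof}

\section{Decomposing coset complexes}\label{decomp}
For a subspace $L\subset V^*$ put $\fu_L=\bigoplus_{\alpha\in L}\fu_\alpha$. Let $\fk_L$ be the subalgebra generated by the $\fu_\gamma$ with $\gamma\notin L$. It is an ideal of $\fg$, and we put $K_L=\exp\fk_L$.

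An object $M$ with an action of $U^{\log}$ is \emph{$s$--negligible} if there are subspaces $L_1,\dots,L_p$ of dimension at most $s$ such that the map
$$\Z[K_{L_1}^{\log}\times\dots\times K_{L_p}^{\log}]\otimes M\to M,\qquad (k_1,\dots,k_p)\otimes z\mapsto(k_1-1)\cdots(k_p-1)z,$$
is zero. For $s<0$ this means $M=0$. These objects are closed under subobjects, quotients and extensions. If all coinvariants $M_{K_{L_j}}$ vanish, the displayed map is a composite of epimorphisms. Therefore
\begin{equation}\label{nak}
\text{an $s$--negligible $M$ with $M_{K_L}=0$ whenever $\dim L\le s$ is zero.}
\end{equation}
The aim of this section is the following result.

\begin{thm}\label{ann}
The objects $H_s(X)$ and $H_s(A_\beta)$ are $s$--negligible.
\end{thm}

\subsection{Half-spaces}
Fix a scale $\omega$. Until the end of the section homology is ordinary homology. We have ordered rings $\cO=(\R^\lin)^\omega\subset\cR=(\R^{\log})^\omega$, and the group $\cU=\exp(\fu\otimes\cR)$ with subgroups $\cU_L=\exp(\fu_L\otimes\cR)$. For $a\in\cV=V\otimes\cO$, the Baker--Campbell--Hausdorff formula shows that
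$$\cU_a=\exp\bigoplus_\alpha\fu_\alpha\otimes e^{\alpha(a)}\cO$$
is a subgroup. The simplices of $\cC^\omega$ are exactly the tuples lying in a left coset of some $\cU_a$.

A \emph{half-space with normal $\theta\in V^*$} is a set $\{a\in\cV\mid\theta(a)\in J\}$, where $J\subset\cO$ is upward closed, and is nonempty if $\theta\ne0$. Write $\Delta(S)$ for the chain complex of all tuples in a set $S$.

\begin{lem}\label{nerve}
If the normals of finitely many half-spaces $\cH_j$ span a space of dimension $e$, then $\Delta(\cV)/\sum_j\Delta(\cH_j)$ has no homology in degrees below $e$.
\end{lem}
\begin{proof}
A half-space with normal $0$ is empty or is all of $\cV$, so we may assume that the normals are nonzero. Passing to a direct limit, we may assume $\cH_j=\{\theta_j\ge c_j\}$. The subcomplex has the homology of the nerve of the $\cH_j$.

By Fourier--Motzkin elimination, this nerve is determined by finitely many real linear inequalities among the $c_j$. So it is the nerve of real half-spaces with the same normals. Their union is the complement of an open convex polyhedron. After dividing by the common kernel of the normals, this is a polyhedron in $\R^e$ containing no line. Its complement is contractible or homotopy equivalent to $S^{e-1}$.
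\end{proof}

\subsection{The decomposition}
Fix a half-space $\cH$ with normal $\beta$. For a tuple $\sigma$ in $\cU$ let $P(\sigma)$ be the set of $a$ such that $\sigma$ lies in a coset of $\cU_a$. Let $Q$ be the complex spanned by the tuples with $P(\sigma)\ne\emptyset$, modulo those with $P(\sigma)\cap\cH\ne\emptyset$. Let $Q_L$ be the subcomplex spanned by tuples in $\cU_L$. Fix $s$, and let $L_1,\dots,L_p$ be the subspaces of dimension at most $s$ which are spanned by $\beta$ and some weights of $\fu$.

\begin{pro}\label{carry}
The complex $Q/\sum_lQ_{L_l}$ has no homology in degrees at most $s$.
\end{pro}
\begin{proof}
Choose a basis $e_1,\dots,e_d$ of $\fu$, with $e_i$ of weight $\alpha_i$, such that each span of $e_i,\dots,e_d$ is an ideal. Every element of $\cU$ is uniquely $g_y=\exp(y_1e_1)\cdots\exp(y_de_d)$. Well-order $\cR$ with $0$ first, and order $\cU$ lexicographically.

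For a tuple $\tau$ in $\cV$ put $\cU_\tau=\bigcap_{a\in\tau}\cU_a$ and $\cO_i(\tau)=\bigcap_{a\in\tau}e^{\alpha_i(a)}\cO$. Among the elements of a coset of $\cU_\tau$ with given $y_1,\dots,y_{i-1}$, the values of $y_i$ form a coset of $\cO_i(\tau)$. So $g_y$ is least in its coset if and only if each $y_i$ is least in $y_i+\cO_i(\tau)$. Applying the same statement to $\cU_L$ shows that a coset which meets $\cU_L$ has its least element in $\cU_L$.

Consider the double complex of pairs $(\tau,\sigma)$ with $\sigma$ in a coset of $\cU_\tau$. Divide by the pairs with $\tau\subset\cH$, and by those with $\sigma$ in some $\cU_{L_l}$. For a remaining $\sigma$, the complex in the variable $\tau$ is $\Delta(P(\sigma))/\Delta(P(\sigma)\cap\cH)$. Hence the total complex computes the homology of $Q/\sum_lQ_{L_l}$.

For fixed $\tau$, the complex splits over the cosets of $\cU_\tau$. If a coset meets some $\cU_{L_l}$, the subcomplex we divide by is a cone on its least element, so the coset contributes nothing. Any other coset contributes $\Z$ in degree $0$. We are left with a complex spanned by pairs $(\tau,g_y)$ such that $\tau\not\subset\cH$, the element $g_y$ is least in $g_y\cU_\tau$, and
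$$\dim\operatorname{span}\big(\beta,\{\alpha_i\mid y_i\ne0\}\big)>s .$$

Passing to a face of $\tau$ enlarges the coset, so it does not increase its least element. We therefore have a well-ordered filtration indexed by $y$. For $y_i\ne0$, let $\cH_i$ be the set of $a$ such that $y_i$ is not least in $y_i+e^{\alpha_i(a)}\cO$. This is a half-space with normal $\alpha_i$. The filtration quotient for $y$ is
$$\Delta(\cV)\Big/\Big(\Delta(\cH)+\sum_{y_i\ne0}\Delta(\cH_i)\Big),$$
and Lemma \ref{nerve} finishes the proof.
\end{proof}

\subsection{Homotopies}
\begin{pro}\label{prism}
If $k_l\in\exp(\fk_{L_l}\otimes\cR)$ for each $l$, then $(k_1-1)\cdots(k_p-1)$ kills $H_j(Q)$ for $j\le s$.
\end{pro}
\begin{proof}
Let $g\in\exp(\fu_\gamma\otimes\cR)$. For $\sigma=(u_0,\dots,u_q)$, let $L(\sigma)$ be the span of $\beta$ and the weights occurring in the $\log u_j$. Put $h\sigma=0$ if $\gamma\in L(\sigma)$, and otherwise
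$$h\sigma=\sum_j(-1)^j(u_0,\dots,u_j,gu_j,\dots,gu_q).$$
In the second case choose $v\in V$ with $\gamma(v)>0$ on which $L(\sigma)$ vanishes. The weights occurring in $\log(u_j^{-1}gu_j)$ lie in $\gamma+L(\sigma)$. So if $a\in P(\sigma)$, then $a+\lambda v\in P(\sigma\cup g\sigma)$ for large $\lambda\in\cO$. This translation preserves $\cH$. Thus $h$ is well defined on $Q$.

The chain map $\phi_g=g-\partial h-h\partial$ is homotopic to $g$. If $\gamma\notin L_l$, the prism identity shows that $\phi_g$ is the identity on $Q_{L_l}$. If $\gamma\in L_l$, then $g$ and $h$ preserve $Q_{L_l}$. So $\phi_g$ preserves every $Q_{L_l}$.

Write $k_l$ as a product of such elements $g$ with weights outside $L_l$. This is possible because they generate the abelianization of the nilpotent group $\exp(\fk_{L_l}\otimes\cR)$. Let $\psi_l$ be the corresponding product of the $\phi_g$. Then $\psi_l-1$ is homotopic to $k_l-1$, kills $Q_{L_l}$, and preserves the other subcomplexes. So $(\psi_1-1)\cdots(\psi_p-1)$ kills $\sum_lQ_{L_l}$. By Proposition \ref{carry} this subcomplex carries $H_j(Q)$.
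\end{proof}

\begin{proof}[Proof of Theorem \ref{ann}]
The complex $C_*(\cC)^\omega$ is $Q$ for $\beta=0$ and $\cH=\emptyset$. The mapping cone of $C_*(\cC_\beta)\to C_*(\cC\times\Z)$ has short differentials. At the scale $\omega$ it is quasi-isomorphic to the direct sum, over $m\in\Z^\omega$, of the complexes $Q$ for $\cH=\{a\mid2^m\in e^{\beta(a)}\cO\}$. By Proposition \ref{prism} and Lemma \ref{transfer}, $H_j(\cC)$ and $H_j(B_\beta)$ are $s$--negligible for $j\le s$. Now apply Proposition \ref{compare}.
\end{proof}

\section{Homology of nilpotent groups with two weights}\label{nil}
Let $K$ be a simply connected nilpotent Lie group. The weights $2+\|k\|$ and $2+\log(1+\|k\|)$ define $K^\lin$ and $K^{\log}$. The homology of each is very large, because the bar complex ignores the topology of $K$. We show that the relative homology is small.

Coning along one-parameter subgroups attaches a singular simplex to each tuple in $K$. This is compatible with faces, degeneracies, left translations and homomorphisms. Integrating left-invariant forms over these simplices gives the van Est chain map $\nu\colon C_*(K)\to\Lambda^*\fk$ from the bar complex to the Chevalley--Eilenberg complex. Its values are polynomials in the coordinates of the tuple.

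\begin{thm}\label{vanest}
The map $\nu$ induces isomorphisms $H_i(K^{\log},K^\lin)\cong H_i(\fk)\otimes_\R\T$ for $i\ge1$.
\end{thm}

In this section a \emph{module} is an object with a unital action of $\Z^{\log}$. Examples are $\R^{\log}$, and $\R/\Z$ with a bounded norm.

\begin{lem}\label{local}
Every module $M$ satisfies $M\otimes^L\T=0$, and hence $M\otimes^L\Z^{\log}\simeq M$. Moreover $\R^\lin\otimes^L\T\simeq\T$.
\end{lem}
\begin{proof}
Division by $t-2$ with remainder is polynomial when the coefficients have the logarithmic norm. By \eqref{digits} this gives $\Z^{\log}\otimes^L\Z^{\log}\simeq\Z^{\log}$, that is, $\Z^{\log}\otimes^L\T=0$. A module $M$ is a retract of $M\otimes^L\Z^{\log}$, which gives the first claim. For the last claim take $M=\R/\Z$.
\end{proof}

\begin{lem}\label{three}
For every $K$ the following hold.
\begin{itemize}
\item[(a)] $H_q(K^{\log};\T)=0$ for $q\ge1$.
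\item[(b)] $H_*(K^\lin;M)\to H_*(K^{\log};M)$ is an isomorphism for every module $M$ with trivial action.
\item[(c)] $\nu$ induces an isomorphism $H_*(K^\lin;\T)\cong H_*(\fk)\otimes_\R\T$.
\end{itemize}
\end{lem}
\begin{proof}
We begin with $K=\R$. Let $D$ be the map induced by doubling on the bar complex of an abelian group. It acts as $2^j$ on the ordinary homology $H_j(\Z^d)$. We claim that $p_q=\prod_{i=1}^q(D-2^i)$ is naturally null-homotopic on the reduced bar complex in degrees at most $q$. Given a natural homotopy $h$ for $p_{q-1}$, let $\iota$ be the universal $q$--simplex for $\Z^q$. Then $(D-2^q)(p_{q-1}\iota-h\partial\iota)$ is a boundary, and a filling extends $(D-2^q)h$ naturally to degree $q$.

Natural homotopies are short. So for a normed abelian group and $q\ge1$, the object $H_q$, with any trivial coefficients, has a finite filtration by the images of the $p_j$. On each quotient $D$ acts as some $2^i$ with $i\ge1$.

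(a) For $\R^{\log}$ and for $\R/\Z$, the powers of $D$ define an action of $\Z[\N]$. By \eqref{digits}, the quotients of the filtration of their integral homology are modules. Lemma \ref{local} shows that both groups have no homology with coefficients in $\T$ in positive degrees.

(b) The map $c\otimes t^m\mapsto D^mc$ gives an exact sequence of flat objects
$$0\to C_*(\R^\lin)\otimes\Z[\N]\xrightarrow{\,t-D\,}C_*(\R^\lin)\otimes\Z[\N]\to C_*(\R^{\log})\to0 .$$
Indeed, over a simplex $\sigma$ this is the augmented complex of a ray whose $m$th vertex has weight $(2+m)(2+2^{-m}\|\sigma\|)$. The least weight is comparable to $2+\log(1+\|\sigma\|)$. The weights between two vertices are bounded by the product of the weights at those vertices. This gives exactness.

Now tensor with $M$. The object $H_q(\R^\lin;M)$ is filtered by modules $M'$ on which $D=2^i$ with $i\ge0$. By \eqref{digits} and Lemma \ref{local}, $t-D$ is injective on $M'\otimes\Z[\N]$ with cokernel $M'$. This proves (b).

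(c) The usual two-term resolution for the infinite cyclic group with linear weight is exact in $\bP$. So its homology with coefficients in $\T$ is $\T$ in degrees $0$ and $1$, and zero otherwise. By the proof of (a) and the spectral sequence of $\Z\to\R\to\R/\Z$, the inclusion into $\R^\lin$ is an isomorphism on this homology. Since $\nu[1]=1$, this proves (c).

For general $K$, choose a central subgroup $Z\cong\R$ and argue by induction on the dimension. Statements (a) and (b) follow from the spectral sequence of $Z\to K\to K/Z$, since $H_q(Z;M)$ is again a module.

For (c), filter the normalized bar complex by the preimages $F_p$ of the skeleta for $K/Z$. A polynomial section and the shuffle product give a short map
$$C_p(K/Z)\otimes C_*(Z)\to F_p/F_{p-1}.$$
For abstract groups this is the quasi-isomorphism underlying the Serre spectral sequence. By Lemma \ref{transfer} it is one in $\bP$. The map $\nu$ sends $F_p$ into $\Lambda^{\le p}\fk\wedge\Lambda^*\fz$. By naturality for $K\times Z\to K$ and Fubini's theorem, it sends this shuffle product to the wedge product. So $\nu$ induces a map to the Hochschild--Serre spectral sequence of $\fz\subset\fk$. With coefficients in $\T$, its effect on $E^2$ is the map $\nu$ for $K/Z$ with coefficients in $\Lambda^q\fz\otimes_\R\T$. This is an isomorphism by induction.
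\end{proof}

\begin{proof}[Proof of Theorem \ref{vanest}]
Let $J^\lin$ and $J^{\log}$ be the cones of $\nu$ in positive degrees, with the linear or the logarithmic weight on both source and target. By Lemmas \ref{local} and \ref{three}, both become acyclic after the derived tensor product with $\T$. By the same lemmas, $J^\lin\to J^{\log}$ becomes a quasi-isomorphism after the derived tensor product with $\Z^{\log}$. So it is a quasi-isomorphism. Equivalently, $\nu$ identifies the relative bar complex with $\Lambda^{\ge1}\fk\otimes_\R\T$ up to quasi-isomorphism.
\end{proof}

\section{Filling functions}\label{proof}
We now combine Theorems \ref{ann} and \ref{vanest}. Let $K\subset U$ be a closed connected normal subgroup of $G$, and write bars for quotients by $K$. The group $\bar G$ is triangulable, with exponential radical $\bar U$ and with the same $V$. Let $\Omega$ be the convex cone generated by the weights of $\bar\fu$. It is generated by the weights of $H_1(\bar\fu)$, which are principal weights of $\fu$.

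\subsection{Coinvariants}
\begin{pro}\label{ss}
Suppose that the weights of $\bar\fu$ are positive on some vector, and that $\tilde H_j(X)=0$ for $j<n-1$. There is a $\bar U^{\log}$--equivariant first quadrant spectral sequence whose abutment in degree $n$ is $\tilde H_{n-1}(X)_K$. It has $E^2_{s,0}=0$ and
$$E^2_{s,i}=H_s\big(\bar G^\lin;\ \Z[\bar G^{\log}]\otimes(H_i(\fk)\otimes_\R\T)\big)\qquad(i\ge1).$$
The complex computing the $i$th row has a finite filtration with quotients $A_\beta(\bar G)$, where $\beta$ runs over the weights of $H_i(\fk)$.
\end{pro}
\begin{proof}
Let $G'$ be $G$ with the weight $w_{\log}(g)+w_\lin(\bar g)$, and define $X'$ like $X$ with $G'$ in place of $G^\lin$. Then $X'$ is the product of $X(\bar G)$ and the contractible simplicial set of all tuples in $K^{\log}$. It is acyclic by Lemma \ref{contract}.

The chain complexes of $X$ and $X'$ are free over $\Z[K^{\log}]$, and $H_j(X',X)=0$ for $j<n$. Therefore
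$$\tilde H_{n-1}(X)_K\cong H_n(K\backslash X',K\backslash X)=H_n\big(G',G^\lin;\Z[\bar G^{\log}]\big).$$
The groups $G'$ and $G^\lin$ are extensions of $\bar G^\lin$ by $K^{\log}$ and $K^\lin$. Take the relative Hochschild--Serre spectral sequence and apply Theorem \ref{vanest}, noting that $\nu$ commutes with conjugation. The filtration comes from a $G$--invariant full flag in $H_i(\fk)$.
\end{proof}

\begin{lem}\label{weights}
Let $\beta$ be a weight of $H_i(\fk)$ with $i\ge1$. If $-\beta\in\Omega$, then $(T_{i+\dim\Omega})$ fails.
\end{lem}
\begin{proof}
We show by induction on $i$ that $\beta\in\beta'+\Omega$ for a weight $\beta'$ of some $H_{i'}(\fu)$ with $1\le i'\le i$. The action of $\bar\fu$ on $H_i(\fk)$ is nilpotent, so we may assume that $\beta$ is a weight of $H_0(\bar\fu;H_i(\fk))$. By the spectral sequence of $\fk\subset\fu$, it is then a weight of $H_i(\fu)$, or of $\Lambda^p\bar\fu\otimes H_{i-p+1}(\fk)$ for some $p\ge2$. If $p\le i$, induction applies. If $p=i+1$, then $\beta$ is a nonempty sum of principal weights lying in $\Omega$, and we take $i'=1$.

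It follows that $-\beta'\in\Omega$. By Carath\'eodory's theorem, $-\beta'$ lies in the cone on at most $\dim\Omega$ principal weights.
\end{proof}

\subsection{The upper bound}
\begin{thm}\label{upper}
If $(T_n)$ holds, then $\tilde H_j(X)=0$ for $j<n$.
\end{thm}
\begin{proof}
By induction on $n\ge1$ it suffices to treat $M=\tilde H_{n-1}(X)$. This object is $(n-1)$--negligible by Theorem \ref{ann}. By \eqref{nak} it is enough to show that $M_{K_L}=0$ whenever $e=\dim L\le n-1$. We use induction on $e$, and put $K=K_L$, so that $\Omega\subset L$.

By $(T_n)$ and Carath\'eodory's theorem, $0$ is not in the convex hull of the principal weights in $L$. So the weights of $\bar\fu$ are positive on some vector, and Proposition \ref{ss} applies. Thus $M_K$ has a finite filtration by subquotients of objects $H_s(A_\beta(\bar G))$, where $s+i=n$, $i\ge1$, and $\beta$ is a weight of $H_i(\fk)$.

If $s\ge e$, then $i+\dim\Omega\le n$, so $-\beta\notin\Omega$ by Lemma \ref{weights}. Then $\beta$ and all weights of $\bar\fu$ are positive on a common vector, and the object vanishes by Lemma \ref{contract}. If $s<e$, the object is $(e-1)$--negligible by Theorem \ref{ann} for $\bar G$.

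So $M_K$ is $(e-1)$--negligible. For $\dim L'<e$, its coinvariants under $K_{L'}$ are a quotient of $M_{K_{L'}}=0$. By \eqref{nak}, $M_K=0$.
\end{proof}

\subsection{The lower bound}
\begin{thm}\label{lower}
If $(T_{n-1})$ holds and $(T_n)$ fails, then $\FV^n(v)\ge\exp(v^\epsilon)$ for some $\epsilon>0$ and all large $v$.
\end{thm}
\begin{proof}
By minimality of $n$, there are a weight $\beta$ of $H_i(\fu)$ and linearly independent principal weights $\alpha_1,\dots,\alpha_k$ with $i+k=n$ and $-\beta=\sum c_j\alpha_j$, all $c_j>0$. The case $k=0$ is allowed. Choose $K$ so that $\bar U=\R^k$, with basis vectors $e_j$ of weight $\alpha_j$. By Theorem \ref{upper}, Proposition \ref{ss} applies.

We first construct a morphism
$$\psi\colon\tilde H_{n-1}(X)\to H_k(A_\beta(\bar G))$$
with $(k-1)$--negligible cokernel. By Lemma \ref{weights}, no $H_{i'}(\fk)$ with $1\le i'<i$ has a weight in $-\Omega$. This has two consequences.

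First, the rows below the $i$th vanish by Lemma \ref{contract}. So there is an edge map $\tilde H_{n-1}(X)\to E^2_{k,i}$. Its cokernel is built from subquotients of terms in the columns $s<k$.

Second, in the spectral sequence of $\fk\subset\fu$, the weight $\beta$ can occur in total degree $i$ only in $H_0(\bar\fu;H_i(\fk))$. So $H_i(\fk)$ has a one-dimensional $G$--quotient of weight $\beta$. This gives a map $E^2_{k,i}\to H_k(A_\beta(\bar G))$, whose cokernel is built from subquotients of objects $H_{k-1}(A_{\beta'}(\bar G))$. By Theorem \ref{ann}, the composite $\psi$ is as required.

Now work in the coset complex of $\bar G$. For $r\in\N$ put $g_j=2^re_j$, and let $\square_r$ be the shuffle product of the edges $(0,g_j)$. It has norm polynomial in $r$, as we see by taking $a$ with $e^{\alpha_j(a)}=2^r$ for all $j$. On each boundary face one coordinate is constant. There we may lower the corresponding $\alpha_j(a)$ until $e^{\beta(a)}=2^r$. So the chains $\square_r\otimes t^r$ define a class $\zeta\in H_k(B_\beta)(\N)$.

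Put $\xi=\prod_j(g_j-1)$. A subspace of dimension less than $k$ misses some $\alpha_j$. Hence a power $\xi^p$ kills the cokernel of $\psi$. The image of $\xi^p\zeta$ in $H_k(A_\beta(\bar G))(\N)$ is therefore $\psi(z)$, for a family of cycles $z_r$ of $X$ of norm polynomial in $r$.

By Proposition \ref{link}, $z$ becomes zero when $\N$ is given the larger weight $w'(r)=2+r+\FV^n((2+r)^C)$. The exact sequence of Proposition \ref{compare} then gives equations
$$\xi^p\square_r\otimes t^r=(t-2)b_r+\partial b'_r+\ell_r ,$$
where $\ell_r$ has norm at most $W=w'(r)^C$ as a chain of $\cC_\beta$.

The chain $\ell_r$ has at most $(k+1)W$ vertices. So for each $j$ there is $y_j\in(0,2^r)$ at distance at least $1/(CW)$ from all their $j$th coordinates. Let $f_j$ be the indicator function of the set where the $j$th coordinate exceeds $y_j$. Then
$$f(u_0,\dots,u_k)=\prod_{j=1}^k\big(f_j(u_j)-f_j(u_{j-1})\big)$$
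is a cup product of coboundaries, hence a cocycle.

Apply the functional $\sigma\otimes t^m\mapsto2^mf(\sigma)$ to the equation. It kills the first two terms on the right. On the left only the untranslated cube contributes, and the value is $\pm2^r$.

Suppose that $\sigma\otimes t^m$ occurs in $\ell_r$ and $f(\sigma)\ne0$. There is $a$ with $F_\sigma(a)\le W$ and $2^m\le We^{\beta(a)}$. The tuple $\sigma$ has width at least $1/(CW)$ in every coordinate, so $e^{-\alpha_j(a)}\le CW^2$ for all $j$. Hence $e^{\beta(a)}\le W^C$ and $2^m\le W^C$. Summing over $\ell_r$ gives $2^r\le w'(r)^C$ for all $r$. Since $\FV^n$ is non-decreasing, the theorem follows.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{upper} and \ref{lower} and Proposition \ref{link}.

\section{Examples}\label{ex}
\subsection{Abelian exponential radicals}
If $\fu$ is abelian, then $H_i(\fu)=\Lambda^i\fu$. So $(T_n)$ says that no $n$ weights have $0$ in their convex hull. For $\mathrm{Sol}_{2n+1}$ the first exceptional dimension is $n+1$, in agreement with \cite{Yo}.

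\subsection{Subgroups of Borel groups}
\begin{cor}
Let $U$ be the unipotent radical of a Borel subgroup of a split real semisimple group. Let $A$ be a connected subgroup of its split torus on which no simple root is trivial. Then $\FV^2,\dots,\FV^n$ are polynomially bounded for $U\rtimes A$ if and only if no $n$ or fewer simple roots, restricted to $A$, have $0$ in their convex hull.
\end{cor}
\begin{proof}
By Kostant's theorem \cite{Ko}, the weights of $H_i(\fu)$ are the $\rho-w\rho$ with $w$ of length $i$ in the Weyl group. For $i\ge1$, each is a nonzero non-negative combination of at most $i$ simple roots. So $(T_n)$ reduces to its case $i=1$.
\end{proof}

\subsection{A mixed obstruction}\label{mixed}
Let $\fu'$ be the algebra of strictly upper triangular $4\times4$ matrices modulo its centre. Let $\R^3$ act on it so that its principal weights $\alpha_1,\alpha_2,\alpha_3$ are independent. The removed centre shows that $\beta=\alpha_1+\alpha_2+\alpha_3$ is a weight of $H_2(\fu')$. Put $\fu=\fu'\times\R$, where the last factor has weight $-3\beta$, and let $G=U\rtimes\R^3$.

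Any three distinct principal weights are independent. The coefficient of $\alpha_1$ in a weight of $\Lambda^*\fu'$ is at most $2$, so $0$ is not a weight of any $H_i(\fu)$ with $i\ge1$. Thus the direct analogues in dimension three of both obstructions of \cite{CT} are absent. Nevertheless $0$ lies between $\beta$ and the principal weight $-3\beta$. So $\FV^2$ is polynomially bounded, while $\FV^3(v)\ge\exp(v^\epsilon)$ for large $v$.

\begin{thebibliography}{99}
\bibitem{Ab} H.~Abels, \emph{Finite presentability of $S$-arithmetic groups. Compact presentability of solvable groups}, Lecture Notes in Math. 1261, Springer, 1987.
\bibitem{AH} H.~Abels and S.~Holz, Higher generation by subgroups, \emph{J. Algebra} 160 (1993).
\bibitem{Aa} H.~\AA berg, Bieri--Strebel valuations (of finite rank), \emph{Proc. London Math. Soc.} 52 (1986).
\bibitem{CT} Y.~Cornulier and R.~Tessera, Geometric presentations of Lie groups and their Dehn functions, \emph{Publ. Math. IH\'ES} 125 (2017).
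\bibitem{Ep} D.~Epstein et al., \emph{Word processing in groups}, Jones and Bartlett, 1992.
\bibitem{Fr} P.~Freyd, Representations in abelian categories, in \emph{Proc. Conf. Categorical Algebra (La Jolla, 1965)}, Springer, 1966.
\bibitem{Gr} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
\bibitem{HMR} P.~Hilton, G.~Mislin and J.~Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.
\bibitem{Ko} B.~Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem, \emph{Ann. of Math.} 74 (1961).
\bibitem{LY1} E.~Leuzinger and R.~Young, The distortion dimension of $\mathbb Q$-rank 1 lattices, \emph{Geom. Dedicata} 187 (2017).
\bibitem{LY2} E.~Leuzinger and R.~Young, Filling functions of arithmetic groups, \emph{Ann. of Math.} 193 (2021).
\bibitem{Me} R.~Meyer, Combable groups have group cohomology of polynomial growth, \emph{Q. J. Math.} 57 (2006).
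\bibitem{No} K.~Nomizu, On the cohomology of compact homogeneous spaces of nilpotent Lie groups, \emph{Ann. of Math.} 59 (1954).
\bibitem{Ok} C.~Okay, Spherical posets from commuting elements, arXiv preprint, 2016.
\bibitem{Os} D.~Osin, Exponential radicals of solvable Lie groups, \emph{J. Algebra} 248 (2002).
\bibitem{SW} R.~Sauer and J.~Weis, Polynomial homological Dehn functions from non-proper actions, arXiv:2606.25897.
\bibitem{Yo} R.~Young, Lipschitz connectivity and filling invariants in solvable groups and buildings, \emph{Geom. Topol.} 18 (2014).
\end{thebibliography}
\end{document}
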